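\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{float}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\key}{\mathrm{key}}
\newcommand{\cnt}{\mathrm{cnt}}

\begin{document}

\title{Exact truss decomposition below the $m^{3/2}$ bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The trussness of an edge is the largest $k$ for which the edge belongs to a subgraph with at least $k$ triangles on each of its edges. The standard peeling algorithm finds the trussness of all $m$ edges in $O(m^{3/2})$ time. Matrix multiplication does better on edges of small trussness, but it has not lowered the worst-case bound for the full decomposition.

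We give a deterministic algorithm which computes the full decomposition exactly in time $O(m^{3/2 - c/\log\log m})$, for a constant $c>0$. To our knowledge, this is the first improvement by more than a polylogarithmic factor. The algorithm tracks individual triangles only for edges which are close to removal. It counts the other triangles in bulk, using a data structure for integer matrix-vector products based on table lookup and polynomial interpolation.
\end{abstract}

\section{Introduction}

Triangles give a simple test for whether an edge of a network lies inside a tightly knit group: its endpoints should have many common neighbors, and the edges to those neighbors should pass the same test. Cohen \cite{cohen} formalized this idea as the truss. We follow the indexing of Burkhardt, Faber \& Harris \cite{bfh}, so that a \emph{$k$-truss} is a graph without isolated vertices having at least $k$ triangles on each edge.

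A union of $k$-trusses is again a $k$-truss. Hence a graph $G=(V,E)$ contains a unique maximal $k$-truss, possibly empty, and these subgraphs shrink as $k$ grows. The \emph{trussness} $\tau(e)$ is the largest $k \geq 0$ such that the maximal $k$-truss contains $e$. The \emph{truss decomposition} problem asks for all the values $\tau(e)$.

The usual method is peeling: for $k = 1, 2, \dots$, keep deleting edges which have fewer than $k$ remaining triangles. Wang \& Cheng \cite{wangcheng} implemented this in $O(m^{3/2})$ time. Burkhardt et al.\ \cite{bfh} gave a simpler implementation with a bound in terms of average degeneracy, which is again $O(m^{3/2})$ in the worst case. These algorithms visit every triangle, and a graph can have $\Theta(m^{3/2})$ triangles.

Triangles can be \emph{counted} polynomially faster than this \cite{ayz}, so it is natural to ask whether peeling must visit them all. Burkhardt et al.\ \cite{bfh} answered this for the \emph{truncated} decomposition, which stops at some level $k_{\text{trunc}} = m^a$. Their algorithm builds on the triangle listing of Bj\"orklund et al.\ \cite{bpvz}, and for $a > 0.4$ it takes $m^{(4+a)/3 + o(1)}$ expected time. The saving disappears at $a = 1/2$, which is the value needed for the full decomposition. Conte et al.\ \cite{conte} obtained faster algorithms on triangle-rich graphs by settling for an approximation to the maximum trussness.

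\subsection{Our contributions and overview}

We show that the $m^{3/2}$ bound can be beaten with neither truncation nor approximation.

\begin{theorem}
\label{thm:main}
There is a constant $c > 0$ and a deterministic algorithm which computes the truss decomposition of any graph with $m$ edges in $O(m^{3/2 - c/\log\log m})$ time and memory.
\end{theorem}

The factor saved exceeds $2^{(\log m)^{1-\epsilon}}$ for every fixed $\epsilon > 0$ and large $m$. It does fall short of a fixed power of $m$: we do not obtain a runtime of $O(m^{3/2 - \epsilon})$. The constant $c$ is very small, and the algorithm is not meant for practical use.

Section~\ref{sec:thin} develops the algebraic tool. It multiplies a thin matrix by a vector in time nearly linear in the length of the output.

\begin{theorem}
\label{thm:thin}
There is a constant $c_0 \in (0,1]$ such that the following holds for all large $N$ and all integers $H$ with $2 \leq H \leq N^{c_0/\log\log N}$. A matrix $M \in \{0,1\}^{N \times H}$ can be preprocessed in $O(N^{3/2})$ time so as to support these operations deterministically:
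\begin{enumerate}
\item Replace a row of $M$, in $O(\sqrt N)$ time.
\item Given $x \in \{0,1\}^H$, compute the integer vector $Mx$, in $\tilde O(N)$ time.
\end{enumerate}
\end{theorem}

Section~\ref{sec:sets} uses this to count and list the common elements of two changing sets. Section~\ref{sec:truss} organizes peeling around these two operations and proves Theorem~\ref{thm:main}. It also shows that a maximal $k$-truss can be maintained under arbitrary edge deletions in the same total time.

\subsection{Peeling in the context of online matrix products}

The obstacle to using fast matrix multiplication is that peeling is sequential. The triangle counts at a vertex are the product of the adjacency matrix with the current neighborhood of that vertex, and the next product we need depends on the outcome of the last one. This is the setting of the online matrix-vector (OMv) problem of Henzinger et al.\ \cite{hkns}. They conjectured that $N$ successive Boolean products with an $N \times N$ matrix cannot be computed in $O(N^{3-\epsilon})$ time.

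Williams \cite{williams} saved a factor of about $\log^2 N$ per product over any fixed finite semiring. Larsen \& Williams \cite{lw} saved a factor $2^{\Omega(\sqrt{\log N})}$ over the Boolean semiring, but their method does not return the exact counts that peeling needs. Alman \& Vassilevska Williams \cite{av} recently obtained polynomial savings for certain ``hinted'' variants, in which the possible queries are revealed in advance. Applying Theorem~\ref{thm:thin} to blocks of columns gives $N^{2 - \Omega(1/\log\log N)}$ time per integer product with no hints. This is not fast enough to contradict the OMv conjecture.

Several ingredients of our proofs are old. Tabulating answers for small blocks goes back to Arlazarov et al.\ \cite{fourrussians}, and tabulating a multivariate polynomial modulo several small primes is the method of Kedlaya \& Umans \cite{ku}. We use a set system with small intersections of the Nisan--Wigderson type \cite{nw}, and a classical straightening argument for symmetric polynomials (see \cite{gs}). The polynomial in Proposition~\ref{prop:maj} is a multilinear version of the modulus-amplifying polynomials of Beigel \& Tarui \cite{bt}, and our use of it resembles the interpolation step in the private information retrieval scheme of Woodruff \& Yekhanin \cite{wy}. On the graph side, the split into heavy and light vertices follows \cite{ayz, bfh}, and ignoring a counter while it is far from its threshold is a standard device in distributed monitoring \cite{cmy}.

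\subsection{Notation}

The input graph has $m$ edges and no isolated vertices. We work in the word RAM with words of logarithmic length. Logarithms are to base $2$, and $[r] = \{1, \dots, r\}$. The notation $\tilde O(\cdot)$ hides factors polylogarithmic in $N$ or $m$.

For $R \subseteq E$, we write $G(R)$ for the subgraph formed by the edges of $R$, and $\triangle_R(e)$ for the number of triangles of $G(R)$ containing $e$. We write $\Sym_j$ for the elementary symmetric polynomial of degree $j$, with $\Sym_0 = 1$.

For a prime $p$, a polynomial over $\mathbb F_p$ is \emph{reduced} if all its exponents are less than $p$. Every function $\mathbb F_p^D \to \mathbb F_p$ is represented by a unique reduced polynomial. It is obtained from any other representing polynomial by repeatedly replacing $z^p$ with $z$.

\section{Thin matrix-vector products}
\label{sec:thin}

Here we prove Theorem~\ref{thm:thin}. The plan is to label the rows of $M$ by monomials and to find a polynomial in which those monomials have the entries of $Mx$ as coefficients. The other coefficients may be arbitrary. We use this freedom to make the value of the polynomial at each point depend on $x$ only through a short sketch. Each value can then be read from a table, and $Mx$ is recovered by interpolation.

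We start with two polynomial identities.

\begin{proposition}
\label{prop:sym}
Let $\mu$ be a monomial in $z_1, \dots, z_\kappa$ with all exponents at most $r$. Then $\mu$ is an integer linear combination of products
$$
g \cdot \Sym_{j_1} \cdots \Sym_{j_r},
$$
where $g$ is a monomial of total degree at most $\kappa^2$ and $j_1, \dots, j_r \in \{0, \dots, \kappa\}$.
\end{proposition}
\begin{proof}
We use induction on the sum of the squares of the exponents, for all $r$ simultaneously. Order the variables so that the exponents are $\lambda_1 \geq \dots \geq \lambda_\kappa$, and put $\lambda_{\kappa+1} = 0$. If $\lambda_j - \lambda_{j+1} \leq 1$ for all $j$, then $\mu$ has degree at most $\kappa^2$, and we take $g = \mu$ and $j_1 = \dots = j_r = 0$.

Otherwise, choose $j$ with $\lambda_j - \lambda_{j+1} \geq 2$, and let $\mu' = \mu/(z_1 \cdots z_j)$. Its exponents $\lambda'_i$ are at most $r-1$, and
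$$
\mu = \Sym_j \cdot \mu' - \sum_{|I| = j,\ I \neq [j]} \mu' \prod_{i \in I} z_i.
$$
The induction hypothesis applies to $\mu'$ with $r-1$ factors, which handles the first term. For $|I| = j$, the monomial $\mu' \prod_{i \in I} z_i$ has exponents at most $r$, and their squares sum to $\sum_i (\lambda'_i)^2 + 2 \sum_{i \in I} \lambda'_i + j$. Since $\lambda'_j > \lambda'_{j+1}$, this is maximized only by $I = [j]$, which gives $\mu$ itself. So the induction hypothesis applies to the remaining terms too.
\end{proof}

For odd $p$, define a polynomial in $y = (y_1, \dots, y_p)$ and $w = (w_1, \dots, w_p)$ by
$$
\Phi(y; w) = \sum_{I \subseteq [p],\ |I| > p/2} \ \prod_{i \in I} y_i \prod_{i \notin I} (w_i - y_i).
$$
When all $w_i = 1$, this is the multilinear polynomial of the majority function.

\begin{proposition}
\label{prop:maj}
Let $b \in \{0,1\}$ and let $\varepsilon = (\varepsilon_1, \dots, \varepsilon_p)$ be indeterminates. Then the difference $\Phi(bw + \varepsilon; w) - b\, w_1 \cdots w_p$ is an integer linear combination of products $\prod_{i \in I} \varepsilon_i \prod_{i \notin I} w_i$ with $|I| > p/2$.
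\end{proposition}
\begin{proof}
After expanding, every monomial contains exactly one of $\varepsilon_i, w_i$ for each $i$. If $b = 0$, then $y_i = \varepsilon_i$, and each summand of $\Phi$ has more than $p/2$ such factors. If $b = 1$, then $w_i - y_i = -\varepsilon_i$. Summing over \emph{all} sets $I$ in the definition of $\Phi$ would give $w_1 \cdots w_p$. So the difference is minus the sum over $|I| < p/2$, and each of these summands has more than $p/2$ factors $-\varepsilon_i$.
\end{proof}

We now fix the parameters
$$
s = \lceil \log H \rceil, \qquad \kappa = 40 (s+1), \qquad D = 256 \kappa,
$$
and a prime $p > 32 \kappa$. Our polynomials are over $\mathbb F_p$, in variables $z = (z_1, \dots, z_D)$. Each column of $M$ is assigned a set of these variables as follows. (The routine proofs of Observations~\ref{obs:design} and~\ref{obs:good} are in Appendix~\ref{app:count}.)

\begin{observation}
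\label{obs:design}
There are sets $Z_1, \dots, Z_H \subseteq \{z_1, \dots, z_D\}$ of size $\kappa$ such that $|Z_a \cap Z_b| \leq \kappa/32$ for all $a \neq b$. They can be found in $2^{O(\kappa)}$ time.
\end{observation}

\begin{definition}[Good monomial]
For $a \in [H]$, the \emph{$a$-excess} of a monomial $\prod_i z_i^{\alpha_i}$ is
$$
\sum_{z_i \in Z_a} \max \Bigl( 0, \ \alpha_i - \frac{p-1}{2} \Bigr).
$$
A monomial is \emph{good} if it is reduced and its $a$-excess is greater than $\kappa p/16$ for every $a \in [H]$. We let $\mathcal G$ denote the set of good monomials.
\end{definition}

\begin{observation}
\label{obs:good}
We have $|\mathcal G| \geq p^D/2$.
\end{observation}

The \emph{sketch} of a vector $x \in \{0,1\}^H$ is the tuple of polynomials $\sigma^x = (\sigma^x_0, \dots, \sigma^x_\kappa)$ given by
$$
\sigma^x_j(z) = \sum_{b \in [H]} x_b \, \Sym_j(Z_b).
$$
Its value at a point of $\mathbb F_p^D$ consists of just $\kappa + 1$ field elements, which for large $H$ is far too little to determine $x$. Nevertheless, any coordinate of $x$ can be extracted from it up to an error which avoids the good monomials.

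\begin{lemma}
\label{lem:decode}
For each $a \in [H]$ and each reduced monomial $\mu$, there is a polynomial $F_{a,\mu}(z, y_0, \dots, y_\kappa)$ with the following property. For every $x \in \{0,1\}^H$, all monomials of
$$
F_{a,\mu}(z, \sigma^x(z)) - x_a \mu
$$
have $a$-excess at most $\kappa p/16$.
\end{lemma}
\begin{proof}
Write $S_j = \Sym_j(Z_a)$, and let $\nu$ be the part of $\mu$ in the variables outside $Z_a$. Apply Proposition~\ref{prop:sym} with $r = p$ to the rest of $\mu$. This expresses $\mu$ as a linear combination of terms $\nu g S_{j_1} \cdots S_{j_p}$, where $g$ has degree at most $\kappa^2$. We define $F_{a,\mu}$ by replacing each such term with
$$
\nu \, g \, \Phi(y_{j_1}, \dots, y_{j_p};\ S_{j_1}, \dots, S_{j_p}).
$$

We have $\sigma^x_j = x_a S_j + \varepsilon_j$, where $\varepsilon_j = \sum_{b \neq a} x_b \Sym_j(Z_b)$. Since $x_a \in \{0,1\}$, Proposition~\ref{prop:maj} shows that $F_{a,\mu}(z, \sigma^x(z)) - x_a \mu$ is a linear combination of products
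$$
\nu \, g \prod_{i \in I} \varepsilon_{j_i} \prod_{i \notin I} S_{j_i}, \qquad I \subseteq [p], \quad |I| > p/2.
$$

Consider a monomial of such a product. There are at most $(p-1)/2$ factors $S_{j_i}$, each multilinear, so together they contribute at most $(p-1)/2$ to any one exponent. The $a$-excess is therefore at most the total degree in $Z_a$ of the other factors. This degree is zero for $\nu$, and at most $\kappa^2 \leq \kappa p/32$ for $g$. By Observation~\ref{obs:design}, it is at most $\kappa/32$ for each factor $\varepsilon_{j_i}$, and there are at most $p$ of these. The sum is at most $\kappa p/16$.
\end{proof}

Now let $A$ be a matrix with rows indexed by $\mathcal G$ and columns by $[H]$. Its \emph{table} is the function $T_A: \mathbb F_p^D \times \mathbb F_p^{\kappa+1} \to \mathbb F_p$ defined by
$$
T_A(z,y) = \sum_{\mu \in \mathcal G} \sum_{a \in [H]} A(\mu, a) \, F_{a,\mu}(z,y).
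$$

\begin{proposition}
\label{prop:coef}
Let $x \in \{0,1\}^H$ and $\mu \in \mathcal G$. In the reduced polynomial of the function $z \mapsto T_A(z, \sigma^x(z))$, the coefficient of $\mu$ is $(Ax)_\mu \bmod p$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:decode}, this function is represented by $\sum_{\mu \in \mathcal G} (Ax)_\mu \, \mu$ plus a combination of monomials, each of which has $a$-excess at most $\kappa p/16$ for some $a$. Reducing a monomial can only lower its exponents, and hence its $a$-excess. So none of the additional monomials reduces to a good one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
We carry out the construction for each of the $s+1$ smallest primes above $32 \kappa$. These are among the first $33 \kappa$ primes, so each is $O(\kappa \log \kappa)$. Their product exceeds $H$ and is at most $2^{O(\kappa \log \kappa)}$. The entries of $Mx$ lie in $\{0, \dots, H\}$, so they can be recovered from their residues by Chinese remaindering.

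Fix one of the primes $p$, and note that $p^D = 2^{O(\kappa \log \kappa)}$. We claim that a table $T_A$ can be written out in $2^{O(\kappa \log \kappa)}$ time. The set $\mathcal G$ is found by enumeration. The expansions of Proposition~\ref{prop:sym} are found by running its induction over all $p^\kappa$ reduced monomials in $\kappa$ variables. Each expansion has $p^{O(\kappa)}$ distinct terms, since a term is determined by a reduced monomial $g$ and the multiplicities of $\Sym_0, \dots, \Sym_\kappa$. Evaluating $\Phi$ from its definition takes $O(p 2^p)$ operations. Multiplying these bounds by the number of table entries and the number of pairs $(\mu,a)$ proves the claim. For a given $x$, the values $\sigma^x(z)$ at all points $z$ can also be computed in $2^{O(\kappa \log \kappa)}$ time.

The assumption on $H$ gives $\kappa \log \kappa = O(c_0 \log N)$ for large $N$. We choose $c_0$ small enough that all the bounds $2^{O(\kappa \log \kappa)}$ above, summed over the primes, are at most $\sqrt N$. In particular, an index into a table fits in a word.

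For each prime, split the rows of $M$ into groups of size $|\mathcal G|$, padding the last group with zero rows, and store the table of each group. This takes $O(N^{3/2})$ time. To replace a row, we rebuild one table per prime in $O(\sqrt N)$ total time.

To answer a query $x$ modulo $p$, we compute the values $\sigma^x(z)$ once and use them for all groups. For each group $A$, we look up the $p^D$ values $T_A(z, \sigma^x(z))$. We then interpolate by applying the inverse of the $p \times p$ Vandermonde matrix along each of the $D$ axes, in $O(D p^{D+1})$ time. By Proposition~\ref{prop:coef}, this yields $Ax \bmod p$. By Observation~\ref{obs:good}, there are at most $2N/p^D + 1 = O(N/p^D)$ groups. The query thus takes $O(N D p)$ time per prime, and $\tilde O(N)$ time in all.
\end{proof}

\section{Dynamic set intersections}
\label{sec:sets}

The triangles on an edge correspond to the intersection of two neighborhoods. We next show how to count and list such intersections while the sets change. The idea is to keep exact answers for slightly outdated copies of the sets, and to correct them at query time.

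\begin{lemma}
\label{lem:sets}
Let $N$ and $H$ be as in Theorem~\ref{thm:thin}. After $O(N^3/H)$ initialization time, we can deterministically maintain sets $X_1, \dots, X_N, Y_1, \dots, Y_N \subseteq [N]$, initially empty, under the following operations:
\begin{enumerate}
\item Insert an element into a set, or delete one, in $\tilde O(N/\sqrt H)$ amortized time.
\item Compute $|X_i \cap Y_j|$, in $\tilde O(N/\sqrt H)$ time.
\item List $X_i \cap Y_j$, in $\tilde O(N/\sqrt H) + O(H |X_i \cap Y_j|)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
Partition $[N]$ into $\lceil N/H \rceil$ blocks of size at most $H$. Each set is stored as a bit array, along with an earlier \emph{snapshot} $\bar X_i$ or $\bar Y_j$ and a log of the updates made since that snapshot. For all $i, j$ and all blocks $W$, we store
$$
C(i,j,W) = |\bar X_i \cap \bar Y_j \cap W|.
$$
For each block $W$ we also keep two instances of Theorem~\ref{thm:thin}. The rows of the first are the indicator vectors of the sets $\bar X_i \cap W$, and the rows of the second are those of the sets $\bar Y_j \cap W$. Initialization takes $O(N^3/H + N^{5/2}/H)$ time.

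When the log of $X_i$ reaches length $\lceil N/\sqrt H \rceil$, we set $\bar X_i = X_i$ and clear the log. For each block $W$, we replace row $i$ of the first matrix, and multiply the second matrix by the indicator vector of $\bar X_i \cap W$. This gives $C(i,j,W)$ for all $j$. The cost is $\tilde O(N^2/H)$, or $\tilde O(N/\sqrt H)$ per logged update. The sets $Y_j$ are treated symmetrically.

For a query $(i,j)$, we copy the values $C(i,j,W)$ for all $W$. For each distinct element of the two logs, we check whether it lies in $X_i \cap Y_j$ and whether it lies in $\bar X_i \cap \bar Y_j$, and adjust the copied value of its block accordingly. This gives all the values $|X_i \cap Y_j \cap W|$ in $\tilde O(N/\sqrt H)$ time. To count the intersection, we add them up. To list it, we scan the blocks with a nonzero value, of which there are at most $|X_i \cap Y_j|$.
\end{proof}

\section{Faster truss decomposition algorithm}
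\label{sec:truss}

Peeling needs to know when the triangle count of an edge falls below $k$. While the count is well above $k$, an occasional recount is enough. Once it is close to $k$, we must follow every change, but only a few changes can occur before the edge is due for removal. We handle the first stage by counting intersections and the second by listing them.

Assume that $m$ is large, and set
$$
t = \bigl\lfloor m^{c_0/(32 \log\log m)} \bigr\rfloor, \qquad N = \lceil 2 t \sqrt m \, \rceil, \qquad B = \lceil \sqrt m / t^5 \rceil.
$$
Then $2 \leq t \leq m^{1/32}$ and $\sqrt m \leq N \leq m$. It follows that $t^{16} \leq N^{c_0/\log\log N}$, so Lemma~\ref{lem:sets} is available for any $H$ with $2 \leq H \leq t^{16}$. Our target runtime is $\tilde O(m^{3/2}/t)$.

\subsection{Algorithm description}

Call a vertex \emph{heavy} if its degree in $G$ exceeds $\sqrt m/t$. There are at most $N$ heavy vertices, and we number them by elements of $[N]$. An edge or triangle is \emph{heavy} if all its vertices are heavy. All other vertices, edges and triangles are \emph{light}.

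\begin{observation}
\label{obs:light}
There are $O(m^{3/2}/t)$ light triangles, and they can be listed in $\tilde O(m^{3/2}/t)$ time.
\end{observation}
\begin{proof}
For each light vertex, test every pair of its neighbors for adjacency by binary search. Since the degrees sum to $2m$, there are at most $2m \cdot \sqrt m/t$ such pairs. Record each triangle only at its first light vertex.
\end{proof}

We store with each edge the list of its light triangles. Let $R$ denote the set of \emph{residual} edges, meaning those not yet removed. Each residual edge is either in a priority queue $Q$, or on a stack $S$ of edges awaiting removal. Each edge of $Q$ is either \emph{dormant} or \emph{watched}, and edges outside $Q$ are neither. At the start, heavy edges are dormant and light edges are watched.

For each $e \in Q$, we keep the number $\ell(e)$ of its residual light triangles and an estimate $h(e)$ of the number of its residual heavy triangles. Light edges have $h(e) = 0$. The queue is ordered by
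$$
\key(e) = \begin{cases}
\ell(e) + h(e) - 2B & \text{if $e$ is dormant,} \\
\ell(e) + h(e) & \text{if $e$ is watched.}
\end{cases}
$$
Each heavy vertex $u$ also has a counter $\cnt(u)$, initially zero.

We use two instances of Lemma~\ref{lem:sets}. In both, $Y_v$ is the set of heavy neighbors of the heavy vertex $v$ in $G(R)$.
\begin{enumerate}
\item The first has $H = t^{16}$ and $X_u = Y_u$. For a heavy edge $e = (u,v)$, the query $\textsc{Count}(e)$ returns $|X_u \cap Y_v|$, the number of residual heavy triangles on $e$.
\item The second has $H = t^4$, and $X_u$ is the set of heavy vertices $w$ such that $(u,w)$ is watched. The query $\textsc{List}(u,v)$ returns the elements of $X_u \cap Y_v$.
\end{enumerate}
These sets and the keys are updated whenever the data defining them change. We leave those updates implicit in Algorithm~\ref{alg:truss}.

\begin{algorithm}[H]
\caption{\label{alg:truss}}
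\begin{algorithmic}[1]
\State Set $R = E$, list the light triangles, and compute $\ell(e)$ for all edges $e$
\State Set $h(e) \gets \textsc{Count}(e)$ for all heavy edges $e$, and insert all edges into $Q$
\For{$k = 1, 2, \dots$ until $R$ is empty}
  \While{some $e \in Q$ has $\key(e) < k$, or $S$ is non-empty} \label{line:while}
    \If{some $e \in Q$ has $\key(e) < k$}
      \If{$e$ is dormant}
        \State $h(e) \gets \textsc{Count}(e)$, and make $e$ watched \label{line:watch}
      \Else
        \State Output $\tau(e) = k-1$, and move $e$ from $Q$ to $S$ \label{line:output}
      \EndIf
    \Else
      \State Pop an edge $e$ from $S$ \label{line:pop}
      \ForAll{light triangles of $G(R)$ with edges $e, f, f'$}
        \State Decrement $\ell(f)$ and $\ell(f')$ \label{line:light}
      \EndFor
      \State Remove $e$ from $R$
      \If{$e$ is heavy}
        \For{both orderings $(u,v)$ of the endpoints of $e$}
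          \State Decrement $h(u,w)$ for all $w \in \textsc{List}(u,v)$ \label{line:list}
          \State Increment $\cnt(u)$
          \If{$\cnt(u) = B$}
            \State $\cnt(u) \gets 0$, and $h(f) \gets \textsc{Count}(f)$ for all dormant edges $f$ at $u$ \label{line:recount}
          \EndIf
        \EndFor
      \EndIf
    \EndIf
  \EndWhile
\EndFor
\end{algorithmic}
\end{algorithm}

We call an iteration of the outer loop a \emph{round}. Each iteration of the inner loop makes an edge watched, moves an edge to $S$, or removes an edge. None of these happens twice to the same edge, so there are at most $3m$ inner iterations in total.

\begin{proposition}
\label{prop:inv}
Whenever line~(\ref{line:while}) is reached, each $e \in Q$ satisfies the following:
\begin{enumerate}
\item[(a)] If $e$ is watched, then $\key(e) = \triangle_R(e)$.
\item[(b)] If $e$ is dormant, then $\key(e) \leq \triangle_R(e) \leq \key(e) + 2B$.
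\end{enumerate}
\end{proposition}
\begin{proof}
Line~(\ref{line:light}) keeps $\ell(e)$ exact, which proves the claim for light edges. So let $e = (u,w)$ be heavy, and let $h^*(e)$ be its true number of residual heavy triangles.

For (a), line~(\ref{line:watch}) sets $h(e) = h^*(e)$ when $e$ becomes watched. From then on, a residual heavy triangle $(u,v,w)$ is lost exactly when $(u,v)$ or $(w,v)$ is removed. When a heavy edge $(u,v)$ is removed, $\textsc{List}(u,v)$ contains $w$ if and only if $(v,w) \in R$. The case of $(w,v)$ is symmetric. Thus $h(e)$ and $h^*(e)$ decrease together.

For (b), we claim that $0 \leq h(e) - h^*(e) \leq \cnt(u) + \cnt(w)$. This holds initially. The value $h^*(e)$ changes only when a heavy edge at $u$ or $w$ is removed. It then drops by at most one, while the counter of that endpoint rises by one. If the counter is reset, line~(\ref{line:recount}) restores $h(e) = h^*(e)$. This proves the claim, and (b) follows because both counters are less than $B$.
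\end{proof}

\begin{theorem}
\label{thm:correct}
Algorithm~\ref{alg:truss} outputs the correct trussness of every edge.
\end{theorem}
\begin{proof}
Let $E_k$ be the edge set of the maximal $k$-truss. At the end of round $k$, the stack is empty and every key is at least $k$. By Proposition~\ref{prop:inv}, every residual edge has $\triangle_R(e) \geq k$, and so $R \subseteq E_k$. In particular, the algorithm stops within $m$ rounds.

Suppose that some edge of $E_k$ is moved to $S$ during the first $k$ rounds, and let $e$ be the earliest one. At that moment $E_k \subseteq R$, so $\triangle_R(e) \geq k$. But $e$ is watched and has $\key(e) < k$, contradicting Proposition~\ref{prop:inv}(a).

Hence $R = E_k$ at the end of round $k$. Since $E_0 = E$, the edges output in round $k$ are exactly those of $E_{k-1} \setminus E_k$.
\end{proof}

\subsection{Putting it together}

The following bound is the reason that most triangles of a dense graph are never visited.

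\begin{proposition}
\label{prop:reports}
The calls to \textsc{List} return at most $2Bm$ elements in total.
\end{proposition}
\begin{proof}
Charge an element $w \in \textsc{List}(u,v)$ to the watched edge $f = (u,w)$. Suppose that $f$ became watched in round $k_0$. Its key was then below $k_0$, so Proposition~\ref{prop:inv}(b) gives $\triangle_R(f) < k_0 + 2B$ from that time on.

Line~(\ref{line:pop}) is reached only when all keys are at least $k$. By Proposition~\ref{prop:inv}(a), we have $\triangle_R(f) \geq k \geq k_0$ just before any removal that charges $f$. Such a removal charges $f$ once and lowers $\triangle_R(f)$ by one. So $f$ is charged at most $2B$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Correctness is Theorem~\ref{thm:correct}. We show that each part of the work takes $\tilde O(m^{3/2}/t)$ time, using $N = \Theta(t \sqrt m)$ and $B = \Theta(\sqrt m/t^5)$.

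\emph{Light triangles.} Each one is inspected at most three times after being listed, so the bound follows from Observation~\ref{obs:light}.

\emph{Maintaining the sets.} Initializing the two instances of Lemma~\ref{lem:sets} takes $O(N^3/t^4) = O(m^{3/2}/t)$ time. Each edge causes $O(1)$ insertions and deletions, each of amortized cost $\tilde O(N/t^2) = \tilde O(\sqrt m/t)$.

\emph{Listing.} There are at most $2m$ calls to \textsc{List}. By Proposition~\ref{prop:reports}, their total cost is
$$
\tilde O(m N/t^2) + O(t^4 B m) = \tilde O(m^{3/2}/t).
$$

\emph{Counting.} The initialization and line~(\ref{line:watch}) make at most $2m$ calls to \textsc{Count}. Line~(\ref{line:recount}) is executed at most $2m/B$ times, and each execution scans the heavy vertices and makes at most $N$ calls. This gives $O(m t^6)$ calls, each of cost $\tilde O(N/t^8) = \tilde O(\sqrt m/t^7)$.

\emph{Bookkeeping.} Heavy edges are located through an $N \times N$ array, of size $O(t^2 m)$. Each change of a key comes from one of the operations counted above and costs $O(\log m)$ additional time. The rounds themselves add $O(m)$ steps.

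Finally, $t = m^{\Omega(1/\log\log m)}$ grows faster than every power of $\log m$. So the runtime is $O(m^{3/2 - c/\log\log m})$ for any $c < c_0/32$. The memory used is bounded by the runtime.
\end{proof}

The algorithm never needs to know which edge will be removed next. It therefore also handles deletions imposed from outside.

\begin{corollary}
\label{cor:dec}
For any $k \geq 1$, the maximal $k$-truss of a graph with $m$ initial edges can be maintained deterministically, under any online sequence of edge deletions, in $O(m^{3/2 - c/\log\log m})$ total time.
\end{corollary}
\begin{proof}
Initialize as in Algorithm~\ref{alg:truss}, and run only round $k$. When an edge is deleted, do nothing if it has already left $R$. Otherwise, move it from $Q$ to $S$ and resume the round. Propositions~\ref{prop:inv} and~\ref{prop:reports} and the runtime analysis are unchanged. The argument of Theorem~\ref{thm:correct}, applied to the maximal $k$-truss of the current graph, shows that this truss equals $G(R)$ whenever the round pauses.
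\end{proof}

Improving Corollary~\ref{cor:dec} to $O(m^{3/2-\epsilon})$ would refute the OMv conjecture, even for $k = 1$, by a reduction in the style of \cite{hkns}. Represent an $N \times N$ Boolean matrix by a bipartite graph, and add vertices $q_1, \dots, q_N$, each joined to all rows and columns. On receiving the $i$th vector, delete the edges from $q_i$ to the columns where that vector is zero. The edges from $q_i$ to the rows which remain in the $1$-truss are then the nonzero entries of the product. This reduction does not apply to the static problem of Theorem~\ref{thm:main}.

\appendix

\section{Two counting estimates}
\label{app:count}

\begin{proof}[Proof of Observation~\ref{obs:design}]
Arrange the variables in $\kappa$ rows of length $256$. A word in $[256]^\kappa$ selects one variable from each row, so it suffices to find $H$ words which pairwise agree in at most $\kappa/32$ positions. Let $j = \lfloor \kappa/32 \rfloor + 1$, so that $j > \kappa/32 \geq s$. The fraction of words agreeing with a given word in at least $j$ positions is at most
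$$
\binom{\kappa}{j} 256^{-j} \leq \Bigl( \frac{3 \kappa}{256 j} \Bigr)^j \leq 2^{-j} \leq \frac{1}{H}.
$$
Thus fewer than $H$ words cannot exclude all others, and a greedy scan of $[256]^\kappa$ finds $H$ suitable words.
\end{proof}

\begin{proof}[Proof of Observation~\ref{obs:good}]
Choose a reduced monomial uniformly at random, and fix $a \in [H]$. The $a$-excess is a sum of $\kappa$ independent terms with values in $[0,p/2]$. Each has mean $(p^2-1)/(8p) \geq p/9$. By Hoeffding's inequality \cite{hoeffding}, such a sum falls at least $\delta$ below its mean with probability at most $\exp(-8\delta^2/(\kappa p^2))$. Taking $\delta = \kappa p (1/9 - 1/16) = 7 \kappa p/144$, the probability that the $a$-excess is at most $\kappa p/16$ is bounded by
$$
\exp(-49 \kappa/2592) \leq 2^{-\kappa/40} = 2^{-s-1} \leq \frac{1}{2H}.
$$
A union bound over $a$ shows that at least half of the $p^D$ reduced monomials are good.
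\end{proof}

\end{document}
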